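\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{estimate}[theorem]{Uniformity estimate}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\title[Progressions in special linear groups]{Progressions in special linear groups over finite fields beyond length three}
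\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Szemer\'edi's theorem with a power saving in $\SL_d(\F_q)$. For every $k$ there is $c=c(k)>0$ such that every subset of density at least $C(d,k)q^{-c}$ contains $k$ distinct elements $x,xg,\dots,xg^{k-1}$. For even $d$ we obtain the asymptotic number of such progressions, with a power-saving error. This solves Tao's mixing problem for progressions of every length in these groups. The previous result beyond length three was qualitative and concerned $k=4$, $d=2$ and shifts $g$ diagonalizable over $\F_q$.

The main difficulty comes from non-split tori, which lie in no Borel subgroup. We use the fact that left and right translations commute to reduce a Gowers norm estimate along tori to functions invariant under a torus on each side. On $\GL_2$ these are functions of one variable, and the estimate becomes a problem on polynomial configurations in $\F_q$ with a free dilation parameter. That problem is solved by degree lowering.
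\end{abstract}
\maketitle

\section{Introduction}

Over a finite field, nonlinear configurations are often forced at much lower densities than arithmetic progressions are. Behrend \cite{Behrend} constructed progression-free subsets of $\F_p$ of density $p^{-o(1)}$, whereas Bourgain--Chang \cite{BC} showed that density $Cp^{-c}$ forces the configuration $x,x+y,x+y^2$.

For three points such theorems are now quite precise; see Peluse \cite{Peluse3}, Dong--Li--Sawin \cite{DLS} and Lewko \cite{Lewko}. Han--Lacey--Yang \cite{HLY} treated polynomial corners in $\F_p^2$. Li--Shen--Truong--Wu \cite{LSTW} then found the corners of any two linearly independent polynomials vanishing at $0$ at density $Cp^{-1/14}$, whatever their degrees. These arguments reduce the count to an explicit exponential sum, and they are specific to three points. For longer polynomial configurations, power savings were obtained by Peluse \cite{PeluseDuke}, Kuca \cite{Kuca} and He--Shao \cite{HeShao}. They rely on repeated differencing, and the exponents depend on the degrees.

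In this paper we pass from three points to arbitrarily many for the basic noncommutative configuration over a finite field,
$$
  x,\qquad xg,\qquad xg^2,\qquad\dots,\qquad xg^{k-1}
  \qquad\qquad (x,g\in\SL_d(\F_q)).
$$
It is polynomial in the matrix entries, but differencing does not simplify it. Gowers \cite{GowersQR} asked about the case $k=3$. Tao \cite{Tao} proved that three-term progressions mix in $\SL_d(\F_q)$, meaning that every dense set contains about as many of them as a random set of the same density. This was extended to finite simple groups by Peluse \cite{PeluseMix} and to quasirandom groups by Bhangale--Harsha--Roy \cite{BHR}.

Tao also raised the problem for longer progressions. He proved mixing for $k=4$ and $d=2$ when $g$ is restricted to be diagonalizable over $\F_q$, without a polynomial bound for the error. To our knowledge, the unrestricted problem has remained open for every $k\geq4$, even in $\SL_2(\F_q)$.

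\begin{theorem}\label{thm:main}
For every $k\geq2$ there is $c=c(k)>0$ with the following property. Let $d\geq2$, let $G=\SL_d(\F_q)$, and let $e_1,\dots,e_k$ be distinct integers. Put $G^\circ=G$ if $d$ is even. If $d$ is odd, let $G^\circ$ be the set of elements whose characteristic polynomial is reducible over $\F_q$. Then, for all $f_1,\dots,f_k:G\to\mathbb C$ bounded by $1$,
\begin{equation}\label{eq:main}
  \frac1{|G|}\sum_{g\in G^\circ}
  \bigg|\E_{x\in G}\prod_{j=1}^k f_j(xg^{e_j})-\prod_{j=1}^k\E f_j\bigg|
  \leq Cq^{-c},
\end{equation}
where $C$ depends only on $d$ and $e_1,\dots,e_k$.
\end{theorem}

There is no restriction on the characteristic. As in \cite{LSTW}, the exponent does not depend on the degree of the configuration. For odd $d$ the theorem omits a proportion at most $1/d$ of the shifts, and we do not prove mixing for those. The omission does not affect the density theorem.

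\begin{corollary}\label{cor:density}
For every $k\geq3$ there is $c=c(k)>0$ such that, for every $d\geq2$ and a suitable $C=C(d,k)$, every $A\subset\SL_d(\F_q)$ with
$$
  |A|\geq Cq^{-c}\,|\SL_d(\F_q)|
$$
contains $k$ distinct elements $x,xg,\dots,xg^{k-1}$.
\end{corollary}

Each progression lies in a coset of a cyclic group. By Behrend's construction, Szemer\'edi's theorem in cyclic groups cannot yield a power saving, so different cosets must be made to interact. The proof does this in two steps.

\smallskip
{\bf The left--right mechanism.} \ \
A generic $g$ lies in a maximal torus $T$, and the count is controlled by Gowers norms along the cosets $xT$. We must show that a function of mean zero has small Gowers norm on most such cosets.

The family of these cosets has two descriptions, because $xT=(xTx^{-1})x$. Hence a function $f$ with polynomial structure along many right orbits also has it along many left orbits. Take multiplicative derivatives of $f$ along a torus acting on the left, and average over that torus. The resulting function is invariant on the left. Since left and right translations commute, it keeps the structure on the right. Repeating this on the other side gives a structured function which is invariant under a torus on each side. If all such functions are essentially constant, the degree of the structure of $f$ can be lowered, and we conclude by induction.

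\smallskip
{\bf The non-split torus.} \ \
Tao's argument for four points takes place in a Borel subgroup, where the cosets of split tori are lines in an affine plane. A non-split torus $K^\times\subset\GL_2(\F_q)$, with $K=\F_{q^2}$, lies in no such subgroup. However, its double cosets are described by a single invariant $\rho\in\F_q$, and
$$
  \rho(ytz)=b+\Tr\bigl(\gamma\,t/\bar t\,\bigr)
  \qquad (t\in K^\times),
$$
where $(b,\gamma)\in\F_q\times K$ is well distributed as $y$ and $z$ vary. Translation in $b$ is a symmetry of this family which does not come from the group. It turns the problem into one about configurations $b+a\phi(t)$ in $\F_q$, where additive Gowers norms are available.

\smallskip
The degree-lowering method is due to Peluse \cite{PeluseDuke}, and Lemma~\ref{lem:interchange} is a form of the dual--difference interchange of Peluse--Prendiville \cite{PP}. We multiply dual functions as in Green--Tao \cite{GT}. The interplay of Gowers norms for commuting actions goes back to Tao--Ziegler \cite{TZ}. The use of an affine subgroup for split tori is Tao's \cite{Tao}, and the formula for $\rho$ is a law of cosines for the finite upper half-plane; compare \cite{Terras}. What is new is the reduction to two-sided invariant functions and its use for non-split tori.

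Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to a uniformity estimate on two small groups. Section~\ref{sec:left-right} develops the left--right mechanism, and Section~\ref{sec:one-variable} treats functions of one variable. Section~\ref{sec:proofs} proves the uniformity estimate and completes the argument. The standard results that we quote are stated in Section~\ref{sec:appendix}.

\section{The reduction to a uniformity estimate along tori}\label{sec:reduction}

We write $\F=\F_q$ and fix a nontrivial additive character $\psi$ of $\F$. Averages, norms and inner products are taken with respect to uniform probability measures, and $\cC$ denotes complex conjugation. A function is \emph{$1$-bounded} if its modulus is at most $1$. The letter $c$ denotes an exponent in $(0,1]$ which depends only on $k$, or on the order $s$ of the Gowers norm in question, and which may change from line to line. Implied constants may also depend on $d$ and the $e_j$. We may therefore assume that $q$ is large.

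Let a finite abelian group $A$ act on a finite set $X$. For $h\in A^s$ and $\omega\in\{0,1\}^s$ put $h^\omega=h_1^{\omega_1}\cdots h_s^{\omega_s}$, and define
$$
  \Delta_hf(x)=\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f(h^\omega x),
  \qquad
  \|f\|_{U^s(A)}^{2^s}=\E_{h\in A^s}\E_{x\in X}\Delta_hf(x).
$$
If $S$ is an abelian subgroup of a finite group $H$, we write $L_S$ and $R_S$ for its actions on $H$ by left and right multiplication. For $f:H\to\mathbb C$ set
$$
  \cN_s(f)=\cN_s^{H,S}(f)
  =\E_{y,z\in H}\,\E_{h\in S^s}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f(yh^\omega z).
$$
Since $yh^\omega z=(yh^\omega y^{-1})yz=yz(z^{-1}h^\omega z)$, we have
\begin{equation}\label{eq:two-sides}
  \cN_s(f)=\E_{S'}\|f\|_{U^s(L_{S'})}^{2^s}=\E_{S'}\|f\|_{U^s(R_{S'})}^{2^s},
\end{equation}
where $S'$ runs over the conjugates of $S$. In particular, $\cN_s^{1/2^s}$ is a seminorm which increases with $s$. It is unchanged by left translation, right translation and the inversion $x\mapsto x^{-1}$.

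When a normal subgroup $N$ of $H$ has been specified, we put
$$
  m(f)=\big\|\E_{n\in N}f(n\,\cdot)\big\|_2 .
$$

\begin{estimate}\label{est:uniformity}
Let $(H,S,N)$ be one of the following triples.
\begin{enumerate}[label=\rm(\Roman*),leftmargin=2.4em]
\item $H=\F\times\F^\times$ with the product $(b,\lambda)(b',\lambda')=(b+\lambda^db',\lambda\lambda')$, $S=\{0\}\times\F^\times$, and $N=\F\times\{1\}$.
\item $H=N=\SL_2(\F)$, and $S$ is the group of elements of norm one in $K=\F_{q^2}$, acting on $K\cong\F^2$ by multiplication.
\end{enumerate}
Then, for every $s\geq1$ and every $1$-bounded $f:H\to\mathbb C$,
\begin{equation}\label{eq:uniformity}
  \cN_s(f)\lesssim\bigl(m(f)+q^{-1}\bigr)^{c}.
\end{equation}
\end{estimate}

This estimate is proved in Section~\ref{sec:proofs}. We first show that it suffices.

\begin{lemma}\label{lem:von-neumann}
Let $T$ be an abelian subgroup of a finite group $G$, and suppose that $T$ embeds in a product of $d$ cyclic groups. For $1$-bounded $f_1,\dots,f_k$ on $G$ and every $i$,
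$$
  \E_{g\in T}\bigg|\E_{x\in G}\prod_{j=1}^kf_j(xg^{e_j})\bigg|
  \lesssim\|f_i\|_{U^k(R_T)}.
$$
\end{lemma}

\begin{proof}
Replace the absolute value by a unimodular weight $\theta(g)$. For $t_0\in T$ and $t_j\in T$, $j\neq i$, substitute
$$
  g\mapsto g\prod_{j\neq i}t_j,
  \qquad
  x\mapsto x\,t_0\prod_{j\neq i}t_j^{-e_j},
$$
and average over these $k$ new variables. The weight does not depend on $t_0$, and the argument of $f_j$ does not depend on $t_j$ for $j\neq i$. By \eqref{eq:box}, the $2^k$-th power of the left-hand side is at most
$$
  \E_{h\in\prod_{j\neq i}T_j}\,\E_x\big|\E_{t\in T}\Delta_hf_i(xt)\big|^2,
  \qquad T_j=\{t^{e_i-e_j}:t\in T\}.
$$
The index of $T_j$ in $T$ is at most $|e_i-e_j|^d$. The summand is nonnegative, so we may extend the average to $h\in T^{k-1}$ at the cost of a constant factor. The resulting expression is $\|f_i\|_{U^k(R_T)}^{2^k}$.
\end{proof}

\begin{proposition}\label{prop:reduction}
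Uniformity Estimate~\ref{est:uniformity} implies \eqref{eq:main}.
\end{proposition}

\begin{proof}
Write each $f_j$ as its mean plus a function of mean zero, and expand. It is enough to treat the case in which some $f=f_i$ has mean zero.

The discriminant of the characteristic polynomial has bounded degree and does not vanish identically on the variety $\SL_d$. Thus it vanishes for a proportion $O(1/q)$ of the elements of $G$, and we discard these. For any other $g$, the algebra $\F[g]$ is a product of fields $\F_{q^{d_1}}\times\dots\times\F_{q^{d_r}}$, and $\F^d$ is a free $\F[g]$-module of rank one. Two such algebras with the same partition $d=d_1+\dots+d_r$ are conjugate under $\GL_d(\F)$. They are also conjugate under $G$, since the determinant maps $\F[g]^\times$ onto $\F^\times$.

Fix a partition occurring in $G^\circ$, and let $T=\F[g]\cap G$ for one $g$ of this type. The group $T$ has at most $|G|/|T|$ conjugates, and they cover all elements of this type. By Lemma~\ref{lem:von-neumann}, the contribution of these elements to \eqref{eq:main} is
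\begin{equation}\label{eq:type}
  \lesssim\E_{T'}\|f\|_{U^k(R_{T'})}\leq\cN_k^{G,T}(f)^{1/2^k}.
\end{equation}

We next construct a homomorphism $\iota:H\to G$ with $\iota(S)\subset T$, where $(H,S,N)$ is as in Uniformity Estimate~\ref{est:uniformity}.

Suppose that $r\geq2$. Then $\F^d=V_1\oplus V_2$, where $V_1$ and $V_2$ are nonzero $\F[g]$-submodules, of dimensions $l_1$ and $l_2$, say. Let $s_\lambda\in T$ act by $\lambda^{l_2}$ on $V_1$ and by $\lambda^{-l_1}$ on $V_2$. Let $\nu$ be a nonzero linear map which vanishes on $V_1$ and sends $V_2$ into $V_1$. Then $s_\lambda\nu s_\lambda^{-1}=\lambda^d\nu$, and $\iota(b,\lambda)=(1+b\nu)s_\lambda$ is a homomorphism from the group in (I).

Suppose that $r=1$. By the definition of $G^\circ$, $d$ is even. We regard $\F[g]$ as a quadratic extension of $\F_{q^{d/2}}$ and take for $\iota$ the resulting inclusion of $\SL_2(\F_{q^{d/2}})$ in $G$. This is case (II) over the field $\F_{q^{d/2}}$.

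In both cases $\iota(n)$ is central in $G$ for at most two elements $n\in N$, and $|N|\geq q$.

For $x,w\in G$ define $f_{x,w}(y)=f(x\iota(y)w)$ on $H$. Gowers norms increase on passing to a subgroup, so
$$
  \cN_k^{G,T}(f)\leq\cN_k^{G,\iota(S)}(f)
  =\E_{x,w}\,\cN_k^{H,S}(f_{x,w})
  \lesssim\bigl(\E_{x,w}\,m(f_{x,w})^2+q^{-1}\bigr)^c .
$$
Expanding the square gives
$$
  \E_{x,w}\,m(f_{x,w})^2
  =\E_{n\in N}\,\E_{x,w}f\bigl(xw^{-1}\iota(n)w\bigr)\overline{f(x)}.
$$
By Schur's lemma, the average of the right translations by $w^{-1}\iota(n)w$ acts on the isotypic component of an irreducible character $\chi$ as the scalar $\chi(\iota(n))/\chi(1)$. Since $f$ has mean zero, Gluck's estimate \eqref{eq:gluck} bounds the last display by $O(q^{-1/2})$. Hence \eqref{eq:type} is $O(q^{-c})$, and we sum over the partitions of $d$.
\end{proof}

\section{Commuting actions and the left--right inequality}\label{sec:left-right}

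Let $A$ act on $X$ as above. The dual function of $f$ of order $s$ is
$$
  \cD_s^Af(x)=\E_{h\in A^s}\prod_{\omega\neq0}\cC^{|\omega|+1}f(h^\omega x).
$$
Thus $\langle f,\cD_s^Af\rangle=\|f\|_{U^s(A)}^{2^s}$, and $\cD_1^Af$ is the average of $f$ over $A$-orbits. Let $\cS_s(A)$ be the convex hull of all functions
\begin{equation}\label{eq:generator}
  x\longmapsto\E_{h\in A^s}\prod_{\omega\neq0}g_\omega(h^\omega x),
  \qquad |g_\omega|\leq1.
\end{equation}
It contains the constants of modulus at most $1$ and the functions $\cD_s^Af$ with $|f|\leq1$.

\begin{lemma}\label{lem:algebra}
If $D\in\cS_s(A)$, then $|\langle f,D\rangle|\leq\|f\|_{U^s(A)}$ for every $f$. The class $\cS_s(A)$ is closed under complex conjugation, under products, and under composition with any permutation of $X$ that commutes with $A$.
\end{lemma}

\begin{proof}
The inequality follows from \eqref{eq:GCS}. Closure under conjugation and under commuting permutations is immediate. Consider two functions of the form \eqref{eq:generator}, built from $(g_\omega)$ and $(g'_\omega)$. Write the variable of the second average as $hh'$, where $h$ is the variable of the first. For fixed $h'$, the product is again of the form \eqref{eq:generator}, with the functions $g_\omega(x)g'_\omega(h'^{\,\omega}x)$. Now average over $h'$.
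\end{proof}

\begin{lemma}\label{lem:interchange}
Let $f$ and $D$ be $1$-bounded, and let $0\leq r<l$. Then
$$
  |\langle D,\cD_l^Af\rangle|^{2^r}
  \leq\E_{h\in A^r}\big|\langle\Delta_hD,\cD_{l-r}^A\Delta_hf\rangle\big|.
$$
\end{lemma}

\begin{proof}
By iteration and Jensen's inequality it is enough to take $r=1$. For $h'\in A^{l-1}$ put
$$
  W_{h'}(x)=D(x)\prod_{\omega'\in\{0,1\}^{l-1}\setminus\{0\}}\cC^{|\omega'|}f(h'^{\,\omega'}x),
  \qquad
  V_{h'}(x)=\E_{a\in A}\overline{\Delta_{h'}f(ax)}.
$$
Then $\langle D,\cD_l^Af\rangle=\E_{h'}\E_xW_{h'}(x)V_{h'}(x)$. The function $V_{h'}$ is $1$-bounded and $A$-invariant, so $W_{h'}$ may be replaced by its average over $A$-orbits. Cauchy--Schwarz gives
$$
  |\langle D,\cD_l^Af\rangle|^2
  \leq\E_{h'}\E_{a\in A}\E_xW_{h'}(x)\overline{W_{h'}(ax)}
  =\E_{a\in A}\langle\Delta_aD,\cD_{l-1}^A\Delta_af\rangle .
  \qedhere
$$
\end{proof}

We will apply this when $D\in\cS_s(B)$ for a second action $B$ commuting with $A$. Lemma~\ref{lem:algebra} then shows that the derivatives $\Delta_hD$ along $A$ still lie in $\cS_s(B)$, with the same order $s$.

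Now let $S$ be an abelian subgroup of a finite group $H$. Since $S'x=x(x^{-1}S'x)$, the left and right dual functions have the same average:
\begin{equation}\label{eq:mean-dual}
  \cD f:=\E_{S'}\cD_s^{L_{S'}}f=\E_{S'}\cD_s^{R_{S'}}f.
\end{equation}
For $1$-bounded $f$ and arbitrary $v$, Lemma~\ref{lem:algebra} and \eqref{eq:two-sides} give
\begin{equation}\label{eq:mean-dual-properties}
  \langle f,\cD f\rangle=\cN_s(f),
  \qquad
  |\langle v,\cD f\rangle|\leq\cN_s(v)^{1/2^s}.
\end{equation}
For a conjugate $S'$ of $S$ and $h\in(S')^{s-1}$, define
\begin{equation}\label{eq:F}
  F_{S',h}(x)=\E_{t\in S'}\Delta_hf(tx),
\end{equation}
where the derivatives are taken for the left action. This function is left $S'$-invariant, and it is right invariant under every subgroup under which $f$ is.

\begin{proposition}\label{prop:left-right}
For every $s\geq1$ and every $1$-bounded $f:H\to\mathbb C$,
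$$
  \cN_s(f)^{4^s}\leq\E_{S'}\E_{h\in(S')^{s-1}}\,\cN_s(F_{S',h}).
$$
\end{proposition}

\begin{proof}
By \eqref{eq:mean-dual-properties}, $\cN_s(f)\leq\|\cD f\|_2$. Use one of the two expressions in \eqref{eq:mean-dual} for each copy of $\cD f$. With $D_{S''}=\cD_s^{R_{S''}}f$, we obtain
$$
  \cN_s(f)^2\leq\E_{S',S''}\big|\langle D_{S''},\cD_s^{L_{S'}}f\rangle\big|.
$$
Apply Lemma~\ref{lem:interchange} to the action $L_{S'}$, with $l=s$ and $r=s-1$. Since $L_{S'}$ commutes with $R_{S''}$, we have $\Delta_hD_{S''}\in\cS_s(R_{S''})$. Therefore
$$
  \cN_s(f)^{2^s}
  \leq\E_{S',S''}\E_h\big|\langle\Delta_hD_{S''},F_{S',h}\rangle\big|
  \leq\E_{S'}\E_h\E_{S''}\|F_{S',h}\|_{U^s(R_{S''})}.
$$
Raise this to the power $2^s$ and use Jensen's inequality and \eqref{eq:two-sides}.
\end{proof}

The following consequence is the inductive step. Given a normal subgroup $N$ of $H$, put
$$
  M(f)=\E_{n\in N}\big|\langle f,f(n\,\cdot)\rangle\big|^2 .
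$$

\begin{lemma}\label{lem:step}
Let $s\geq1$. If $s\geq2$, assume that \eqref{eq:uniformity} holds at order $s-1$ for all $1$-bounded functions on $H$. Let $f$ be $1$-bounded, and suppose that all the functions $F=F_{S',h}$ in \eqref{eq:F} satisfy
\begin{equation}\label{eq:invariant-bound}
  \cN_s(F)\lesssim\bigl(|\E F|+q^{-1}\bigr)^c.
\end{equation}
Then $\cN_s(f)\lesssim(M(f)+q^{-1})^c$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:left-right}, \eqref{eq:invariant-bound} and concavity,
$$
  \cN_s(f)\lesssim\bigl(\E_{S',h}|\E F_{S',h}|^2+q^{-1}\bigr)^c.
$$
If $s=1$, then $\E F_{S',h}=\E f$, and $|\E f|^4\leq m(f)^4\leq M(f)$.

If $s\geq2$, put $f_g(x)=f(x)\overline{f(xg)}$ for $g\in H$. Then
$$
  \E_{S',h}|\E F_{S',h}|^2
  =\E_{S',h}\,\E_{x,g}\Delta_hf(x)\overline{\Delta_hf(xg)}
  =\E_g\,\cN_{s-1}(f_g)
  \lesssim\bigl(\E_g\,m(f_g)^2+q^{-1}\bigr)^c.
$$
Finally, $x$ and $xg$ are independent, so
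$$
  \E_g\,m(f_g)^2
  =\E_{n\in N}\E_{x,g}f(x)\overline{f(nx)}\;\overline{f(xg)}f(nxg)=M(f).
  \qedhere
$$
\end{proof}

\section{A uniformity estimate for functions of one variable}\label{sec:one-variable}

This section contains the commutative part of the proof. Let $T$ be a finite abelian group and let $\phi:T\to\F$ be a function. For $\Phi:\F\to\mathbb C$ define
$$
  \widetilde\Phi(t,a,b)=\Phi\bigl(b+a\phi(t)\bigr)
  \qquad\text{on }X=T\times\F\times\F.
$$
The group $T$ acts on $X$ through the first coordinate, and the additive group $\F$ acts through the last. These two actions commute.

\begin{proposition}\label{prop:one-variable}
Let $s\geq1$ and $0<\varepsilon\leq1$. Suppose that, for uniformly random $t\in T$ and $h\in T^s$, each of the following events has probability at most $\varepsilon$:
\begin{enumerate}[label=\rm(\roman*),leftmargin=2.2em]
\item two of the $2^s$ values $\phi(th^\omega)$ coincide;
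\item $\sum_\omega(-1)^{|\omega|}\phi(th^\omega)=0$.
\end{enumerate}
Then every $1$-bounded $\Phi$ satisfies
$$
  \|\widetilde\Phi\|_{U^s(T)}\lesssim|\E\Phi|+\varepsilon^c,
$$
where $c$ and the implied constant depend only on $s$.
\end{proposition}

\begin{proof}
By the triangle inequality we may assume that $\E\Phi=0$. Put
$$
  D_0=\cD_s^T\widetilde\Phi,
  \qquad
  D=\tfrac12(D_0-\E D_0)\in\cS_s(T),
  \qquad
  \Psi(x)=\E_{t,a}D\bigl(t,a,x-a\phi(t)\bigr).
$$
Then $\Psi$ is $1$-bounded, $\E\Psi=0$, and
\begin{equation}\label{eq:adjoint}
  \langle D,\widetilde v\rangle=\langle\Psi,v\rangle
  \qquad\text{for every }v:\F\to\mathbb C.
\end{equation}
Taking $v=\Phi$ and then $v=\Psi$, and using Lemma~\ref{lem:algebra}, we get
\begin{equation}\label{eq:chain}
  \|\widetilde\Phi\|_{U^s(T)}^{2^s}\leq2\|\Psi\|_2,
  \qquad
  \|\Psi\|_2^2\leq\|\widetilde\Psi\|_{U^s(T)}.
\end{equation}
For fixed $t$ and $h$ outside the event (i), the product $\prod_\omega\cC^{|\omega|}\Psi(b+a\phi(th^\omega))$ involves $2^s$ distinct slopes. Hence \eqref{eq:slopes} gives
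\begin{equation}\label{eq:additive-control}
  \|\widetilde\Psi\|_{U^s(T)}^{2^s}\leq\|\Psi\|_{U^{2^s-1}(\F)}+\varepsilon.
\end{equation}

It remains to bound the additive Gowers norms of $\Psi$. Write $\beta_l=\|\Psi\|_{U^l(\F)}^{2^l}$, so that $\beta_1=0$. We claim that
\begin{equation}\label{eq:lowering}
  \beta_l^{2^{l-2}}\leq\beta_{l-1}+\varepsilon^{1/2^s}
  \qquad(l\geq2).
\end{equation}
The map $v\mapsto\widetilde v$ respects products and additive translations. Thus \eqref{eq:adjoint} gives $\beta_l=\langle D,\cD_l^{\F}\widetilde\Psi\rangle$. By Lemma~\ref{lem:interchange} for the action of $\F$,
$$
  \beta_l^{2^{l-2}}
  \leq\E_{u\in\F^{l-2}}\big|\langle\Delta_uD,\cD_2^{\F}\Delta_u\widetilde\Psi\rangle\big|.
$$
Put $\psi_\xi(x)=\psi(\xi x)$. For a function $v$ on $\F$ we have $\cD_2^{\F}v=\sum_\xi|\widehat v(\xi)|^2\,\widehat v(\xi)\psi_\xi$, where $\widehat v(\xi)=\langle v,\psi_\xi\rangle$. Consequently,
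$$
  \beta_l^{2^{l-2}}
  \leq\E_u\sum_{\xi\in\F}\big|\widehat{\Delta_u\Psi}(\xi)\big|^3\,
  \big|\langle\Delta_uD,\widetilde\psi_\xi\rangle\big|.
$$
The term $\xi=0$ contributes at most $\E_u|\E\Delta_u\Psi|^2=\beta_{l-1}$.

For $\xi\neq0$, averaging over $a$ shows that $\|\widetilde\psi_\xi\|_{U^s(T)}^{2^s}$ is the probability of the event (ii). Since $\Delta_uD\in\cS_s(T)$, the inner product is at most $\varepsilon^{1/2^s}$. By Parseval's identity the cubes of the Fourier coefficients have sum at most $1$. This proves \eqref{eq:lowering}.

Iterating \eqref{eq:lowering} gives $\beta_{2^s-1}\lesssim\varepsilon^c$. The proposition now follows from \eqref{eq:additive-control} and \eqref{eq:chain}.
\end{proof}

\section{The proofs of the uniformity estimates}\label{sec:proofs}

\subsection{The affine group}

Let $(H,S,N)$ be as in case (I) of Uniformity Estimate~\ref{est:uniformity}.

\begin{lemma}\label{lem:affine-invariant}
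Every $1$-bounded $F$ which is left invariant under a conjugate of $S$ satisfies \eqref{eq:invariant-bound}.
\end{lemma}

\begin{proof}
After a translation and an inversion, $F$ is right $S$-invariant, so $F(b,\lambda)=\Phi(b)$ with $\E\Phi=\E F$. We have
$$
  F\bigl((b,\lambda)(0,t)(a,\mu)\bigr)=\Phi\bigl(b+a(\lambda t)^d\bigr).
$$
Hence $\cN_s(F)=\|\widetilde\Phi\|_{U^s(\F^\times)}^{2^s}$ for $\phi(t)=t^d$. Any two vertices of a random cube are independent, $\phi$ is at most $d$-to-one, and
$$
  \sum_\omega(-1)^{|\omega|}\phi(th^\omega)=t^d\prod_{i=1}^s(1-h_i^d).
$$
Proposition~\ref{prop:one-variable} therefore applies with $\varepsilon\lesssim1/q$.
\end{proof}

\begin{proof}[Proof of Uniformity Estimate~\ref{est:uniformity} in case {\rm(I)}]
We use induction on $s$. Expand a $1$-bounded function $v$ on $H$ in the first coordinate:
$$
  v=\sum_{\xi\in\F}v_\xi,
  \qquad
  v_\xi(b,\lambda)=\theta_\xi(\lambda)\psi(\xi b),
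  \qquad |\theta_\xi|\leq1.
$$
Then $m(v)=\|v_0\|_2$ and $M(v)=\sum_\xi\|v_\xi\|_2^4\leq\max_\xi\|v_\xi\|_2^2$. Lemmas~\ref{lem:step} and~\ref{lem:affine-invariant} give
\begin{equation}\label{eq:atom}
  \cN_s(v)\lesssim\Bigl(\max_\xi\|v_\xi\|_2+q^{-1}\Bigr)^c.
\end{equation}

For $\xi\neq0$, the composition of $v_\xi$ with inversion is $\theta_\xi(\lambda^{-1})\psi(-\xi\lambda^{-d}b)$. Each frequency occurs here for at most $d$ values of $\lambda$, so every component of this function has norm $O(q^{-1/2})$. Applying \eqref{eq:atom} to it, we obtain
\begin{equation}\label{eq:atom-small}
  \cN_s(v_\xi)\lesssim q^{-c}\qquad(\xi\neq0).
\end{equation}

Now let $f$ be $1$-bounded. Since $\cN_s(f_0)\leq\|f_0\|_1\leq m(f)$, the triangle inequality reduces us to the case $f_0=0$. Put $D=\cD f$ and $D'=\frac12(D-D_0)$. By \eqref{eq:mean-dual-properties} and \eqref{eq:atom-small},
$$
  \|D_\xi\|_2^2=\langle D_\xi,D\rangle\leq\cN_s(D_\xi)^{1/2^s}\lesssim q^{-c}
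  \qquad(\xi\neq0).
$$
Thus all components of $D'$ are small, and \eqref{eq:atom} gives $\cN_s(D')\lesssim q^{-c}$. Finally,
$$
  \cN_s(f)=2\langle f,D'\rangle\leq2\|D'\|_2,
  \qquad
  2\|D'\|_2^2=\langle D',D\rangle\leq\cN_s(D')^{1/2^s}\lesssim q^{-c}.
  \qedhere
$$
\end{proof}

\subsection{Double cosets of the non-split torus}

Let $K=\F_{q^2}$, with conjugation $\sigma:v\mapsto\bar v$, norm $\Nm$ and trace $\Tr$. Let $K^1$ be the group of the $q+1$ elements of norm one. The map $t\mapsto t/\bar t$ is a homomorphism from $K^\times$ onto $K^1$.

In this subsection we work with
$$
  H=\GL_2(\F),\qquad S=K^\times,\qquad N=\SL_2(\F).
$$
Every $\F$-linear map $x:K\to K$ is uniquely of the form $x=\alpha+\beta\sigma$ with $\alpha,\beta\in K$, and $\det x=\Nm\alpha-\Nm\beta$. For $x\in H$ define
$$
  \rho(x)=\frac{\Nm\alpha}{\det x},
  \qquad\text{so that}\qquad
  \rho(x)-1=\frac{\Nm\beta}{\det x}.
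$$

\begin{lemma}\label{lem:double-cosets}
The fibres of $\rho$ are the double cosets $K^\times xK^\times$. Each value $r\notin\{0,1\}$ is taken with probability $(q+1)/(q^2-q)$, and each of $0$ and $1$ with probability $1/(q^2-q)$.

For $y,z\in H$ there are $b=b(y,z)\in\F$ and $\gamma=\gamma(y,z)\in K$ such that
\begin{equation}\label{eq:cosine}
  \rho(ytz)=b+\Tr\bigl(\gamma\,t/\bar t\,\bigr)\qquad(t\in K^\times).
\end{equation}
For uniformly random $y$ and $z$, we have $\gamma=0$ with probability $O(q^{-2})$, and $(b,\gamma)$ takes each value in $\F\times K^\times$ with probability $O(q^{-3})$.
\end{lemma}

\begin{proof}
For $t_1,t_2\in K^\times$,
$$
  t_1(\alpha+\beta\sigma)t_2=t_1t_2\alpha+t_1\bar t_2\beta\sigma.
$$
Thus $\rho$ is constant on double cosets. The fibres over $0$ and $1$ are $K^\times\sigma$ and $K^\times$. On any other fibre, $\alpha\beta\neq0$ and the norm of $\beta/\alpha$ is fixed. The choice of $t_2$ multiplies $\beta/\alpha$ by an arbitrary element of $K^1$, and the choice of $t_1$ then makes $\alpha$ arbitrary. So this fibre is a single double coset, with $(q^2-1)(q+1)$ elements. Dividing by $|H|=(q^2-1)(q^2-q)$ gives the probabilities.

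Let $y=\alpha_1+\beta_1\sigma$ and $z=\alpha_2+\beta_2\sigma$, and write $\rho_1=\rho(y)$, $\rho_2=\rho(z)$. The $K$-linear part of $ytz$ is $\alpha_1\alpha_2t+\beta_1\bar\beta_2\bar t$. Taking its norm and dividing by $\det y\det z\Nm t$, we obtain \eqref{eq:cosine} with
$$
  b=P+Q,
  \qquad
  \gamma=\frac{\alpha_1\alpha_2\bar\beta_1\beta_2}{\det y\det z},
  \qquad
  \Nm\gamma=PQ,
$$
where $P=\rho_1\rho_2$ and $Q=(\rho_1-1)(\rho_2-1)$. In particular, $\gamma=0$ exactly when $\rho_1$ or $\rho_2$ lies in $\{0,1\}$.

The pair $(b,\Nm\gamma)$ determines $(P,Q)$ up to order. Since $\rho_1+\rho_2=1+P-Q$, it determines $(\rho_1,\rho_2)$ up to four possibilities. Hence it takes each value with probability $O(q^{-2})$. Replacing $y$ by $yt$ leaves $b$ unchanged and multiplies $\gamma$ by $t/\bar t$. So, given $b$ and a nonzero value of $\Nm\gamma$, the element $\gamma$ is uniformly distributed over $q+1$ values.
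\end{proof}

\begin{lemma}\label{lem:bi-invariant}
Let $F:H\to\mathbb C$ be $1$-bounded, left invariant under one conjugate of $K^\times$, and right invariant under another. Then $F$ satisfies \eqref{eq:invariant-bound}.
\end{lemma}

\begin{proof}
After translating on both sides, we may assume that both subgroups are $K^\times$. By Lemma~\ref{lem:double-cosets}, $F=\Phi\circ\rho$ with $\E\Phi=\E F+O(1/q)$. We have
$$
  \cN_s(F)=\E_{y,z}\big\|t\mapsto F(ytz)\big\|_{U^s(K^\times)}^{2^s},
$$
and the summand is nonnegative. The bound on the distribution of $(b,\gamma)$ therefore gives
$$
  \cN_s(F)\lesssim q^{-2}+
  \E_{\gamma\in K^\times}\E_{b\in\F}
  \big\|t\mapsto\Phi\bigl(b+\phi_\gamma(t)\bigr)\big\|_{U^s(K^\times)}^{2^s},
  \qquad
  \phi_\gamma(t)=\Tr\bigl(\gamma\,t/\bar t\,\bigr).
$$
Replace $\gamma$ by $a\gamma$ and average over $a\in\F^\times$. By positivity we may also include $a=0$. Since $\phi_{a\gamma}=a\phi_\gamma$, it now suffices to check the hypotheses of Proposition~\ref{prop:one-variable} for $\phi=\phi_\gamma$, with $\varepsilon\lesssim1/q$, for every $\gamma\in K^\times$.

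For $\gamma'\in K^\times$, the map $\tau\mapsto\Tr(\gamma'\tau)=\gamma'\tau+\bar\gamma'/\tau$ is at most two-to-one on $K^1$. Any two vertices of a random cube are independent, so the event (i) has probability $O(1/q)$. With $\tau=t/\bar t$ and $\eta_i=h_i/\bar h_i$,
$$
  \sum_\omega(-1)^{|\omega|}\phi_\gamma(th^\omega)
  =\Tr\Bigl(\gamma\tau\prod_{i=1}^s(1-\eta_i)\Bigr).
$$
Unless some $\eta_i$ equals $1$, this vanishes for at most two values of $\tau$. So the event (ii) also has probability $O(1/q)$.
\end{proof}

\begin{proposition}\label{prop:GL2}
The estimate \eqref{eq:uniformity} holds for $(\GL_2(\F),K^\times,\SL_2(\F))$ at every order $s$.
\end{proposition}

\begin{proof}
Subtract from $f$ its average over $N$ and apply \eqref{eq:quasirandom} to the left action of $N$. This gives
\begin{equation}\label{eq:M-m}
  M(f)\leq m(f)^4+\frac2{q-1}
\end{equation}
for every $1$-bounded $f$. We argue by induction on $s$, using Lemma~\ref{lem:step} twice.

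Suppose first that $f$ is right invariant under a conjugate of $K^\times$. The functions $F_{S',h}$ are then invariant on both sides, and they satisfy \eqref{eq:invariant-bound} by Lemma~\ref{lem:bi-invariant}. Lemma~\ref{lem:step} and \eqref{eq:M-m} give \eqref{eq:uniformity} for $f$. Moreover $m(f)=|\E f|$, because $K^\times N=H$. Thus $f$ itself satisfies \eqref{eq:invariant-bound}. By inversion, so does every $1$-bounded function which is left invariant under a conjugate of $K^\times$.

Now let $f$ be an arbitrary $1$-bounded function. The functions $F_{S',h}$ are left invariant, so they satisfy \eqref{eq:invariant-bound} by the previous paragraph. Lemma~\ref{lem:step} and \eqref{eq:M-m} complete the induction.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Uniformity Estimate~\ref{est:uniformity} in case {\rm(II)}]
Here $m(f)=|\E f|$. By monotonicity we may take $s\geq2$. When $q$ is odd, we split $f$ into its even and odd parts, and so assume that $f(-x)=\pm f(x)$. Choose a character $\chi$ of $\F^\times$ with $f(-x)=\chi(-1)f(x)$. Define $f^\sharp$ on $\GL_2(\F)$ by
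$$
  f^\sharp(\zeta x)=\chi(\zeta)f(x)
  \qquad(\zeta\in\F^\times,\ x\in\SL_2(\F)),
$$
and by $f^\sharp=0$ on matrices whose determinant is not a square. Then $m(f^\sharp)\leq|\E f|$.

Since $\GL_2(\F)=K^\times\SL_2(\F)$, we can write
$$
  \cN_s^{\GL_2,K^\times}(f^\sharp)
  =\E_{z\in\SL_2}\E_{x\in\GL_2}\E_{h\in(K^\times)^s}
  \prod_\omega\cC^{|\omega|}f^\sharp(xz^{-1}h^\omega z).
$$
The product vanishes unless $x,h_1,\dots,h_s$ all have square determinant, an event of probability at least $2^{-s-1}$. Conditionally on this event, they are independent uniform scalar multiples of uniform elements of $\SL_2(\F),K^1,\dots,K^1$. The values of $\chi$ cancel because $s\geq2$. Hence
$$
  \cN_s^{\SL_2,K^1}(f)\leq2^{s+1}\cN_s^{\GL_2,K^\times}(f^\sharp),
$$
and Proposition~\ref{prop:GL2} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:density}]
Both cases of Uniformity Estimate~\ref{est:uniformity} are now established, so the theorem follows from Proposition~\ref{prop:reduction}.

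An element with irreducible characteristic polynomial lies in a conjugate of the group $T$ of elements of norm one in $\F_{q^d}$. The Galois group shows that $T$ has index at least $d$ in its normalizer in $G$. Such elements therefore form a proportion at most $1/d$ of $G$, and $|G^\circ|\geq\frac23|G|$ for every $d$.

Let $A$ have density $\delta$. Apply the theorem with $f_j=\mathbf 1_A$ and $e_j=j-1$. There are at least
$$
  \bigl(\tfrac23\delta^k-O(q^{-c})\bigr)|G|^2
$$
pairs $(x,g)$ with $x,xg,\dots,xg^{k-1}\in A$. The elements $g$ of order less than $k$ lie on a proper subvariety of bounded degree, so they account for $O(|G|^2/q)$ pairs. If $\delta\geq Cq^{-c/k}$ with $C$ large, some progression in $A$ has distinct terms.
\end{proof}

\begin{remark}
For odd $d$ the omitted shifts lie in the tori coming from $\F_{q^d}$. Proposition~\ref{prop:left-right} is valid for these as well. What we lack is an analogue of Lemma~\ref{lem:bi-invariant}, since the space of double cosets then has dimension $(d-1)^2$.
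\end{remark}

\begin{remark}
The corresponding statement for corners does not extend to all dimensions. Austin \cite{Austin} proved a power-saving theorem for the corners $(x_1,x_2)$, $(x_1g,x_2)$, $(x_1,x_2g)$ over $G=\SL_2(\F_q)$. In $G^3$ the expected counting formula is false. Let $r_j$ be the first row of $x_j$, with indices modulo $3$, and let $f_j(x_1,x_2,x_3)$ be $\psi$ of the first coordinate of $\det(r_{j+1},r_{j+2})\,r_j$. Since $\sum_j\det(r_{j+1},r_{j+2})\,r_j=0$, we have
$$
  f_1(x_1g,x_2,x_3)\,f_2(x_1,x_2g,x_3)\,f_3(x_1,x_2,x_3g)=1
$$
identically. On the other hand, the average of $f_j$ over $x_j$ has $L^1$ norm $O(1/q)$.
\end{remark}

\section{Appendix: Preliminaries on Gowers norms and representations}\label{sec:appendix}

\subsection{Gowers norms}

The following facts can be found in \cite{GowersSz} and \cite[Appendix~B]{GTlinear}. They pass from abelian groups to their actions by averaging over orbits.

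The quantity $\|\cdot\|_{U^s(A)}$ is a seminorm, it increases with $s$, and
\begin{equation}\label{eq:GCS}
  \bigg|\E_{h\in A^s}\E_x\prod_{\omega}\cC^{|\omega|}f_\omega(h^\omega x)\bigg|
  \leq\prod_\omega\|f_\omega\|_{U^s(A)}.
\end{equation}
If $A'$ is a subgroup of $A$, then $\|f\|_{U^s(A)}\leq\|f\|_{U^s(A')}$. To see this, replace $A$ by $A'$ in one variable $h_i$ at a time. At each step, the $L^2$ norm of an average over $A$ is at most that of the average over $A'$.

Let $\varphi,b_1,\dots,b_l$ be functions on a product $Y_1\times\dots\times Y_l$ of finite sets, where $b_j$ is $1$-bounded and independent of the $j$-th coordinate. Then
\begin{equation}\label{eq:box}
  \bigg|\E_y\,\varphi(y)\prod_{j=1}^lb_j(y)\bigg|^{2^l}
  \leq\E_{y^{(0)},y^{(1)}}\prod_{\omega\in\{0,1\}^l}
  \cC^{|\omega|}\varphi\bigl(y_1^{(\omega_1)},\dots,y_l^{(\omega_l)}\bigr).
\end{equation}
In particular, for $l\geq1$, distinct $\lambda_0,\dots,\lambda_l\in\F$ and $1$-bounded $v_0,\dots,v_l$,
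\begin{equation}\label{eq:slopes}
  \bigg|\E_{a,b\in\F}\prod_{j=0}^lv_j(b+a\lambda_j)\bigg|\leq\|v_0\|_{U^l(\F)}.
\end{equation}
This follows from \eqref{eq:box} after substituting $a\mapsto a+\sum_{j\geq1}y_j$ and $b\mapsto b-\sum_{j\geq1}\lambda_jy_j$.

\subsection{Representations}

By a theorem of Frobenius, every nontrivial irreducible representation of $\SL_2(\F_q)$ has dimension at least $(q-1)/2$. Together with Schur orthogonality, this gives
\begin{equation}\label{eq:quasirandom}
  \E_{n\in\SL_2(\F_q)}|\langle v,\pi(n)v\rangle|^2\leq\frac{2\|v\|^4}{q-1}
\end{equation}
for every unitary representation $\pi$ without nonzero invariant vectors; see \cite{GowersQR,BT}.

We also use Gluck's estimate \cite{Gluck}. If $q$ is large, $\chi$ is a nontrivial irreducible character of $\SL_d(\F_q)$, and $g$ is not central, then
\begin{equation}\label{eq:gluck}
  |\chi(g)|\lesssim q^{-1/2}\chi(1).
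\end{equation}

\begin{thebibliography}{99}

\bibitem{Austin}
T.~Austin,
\emph{Ajtai--Szemer\'edi theorems over quasirandom groups},
in: Recent trends in combinatorics, IMA Vol. Math. Appl. \textbf{159}, Springer, 2016, 453--484.

\bibitem{Behrend}
F.~A. Behrend,
\emph{On sets of integers which contain no three terms in arithmetical progression},
Proc. Natl. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

\bibitem{BT}
V.~Bergelson and T.~Tao,
\emph{Multiple recurrence in quasirandom groups},
Geom. Funct. Anal. \textbf{24} (2014), 1--48.

\bibitem{BHR}
A.~Bhangale, P.~Harsha and S.~Roy,
\emph{Mixing of 3-term progressions in quasirandom groups},
in: 13th Innovations in Theoretical Computer Science Conference, LIPIcs \textbf{215}, 2022.

\bibitem{BC}
J.~Bourgain and M.-C.~Chang,
\emph{Nonlinear Roth type theorems in finite fields},
Israel J. Math. \textbf{221} (2017), 853--867.

\bibitem{DLS}
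D.~Dong, X.~Li and W.~Sawin,
\emph{Improved estimates for polynomial Roth type theorems in finite fields},
J. Anal. Math. \textbf{141} (2020), 689--705.

\bibitem{Gluck}
D.~Gluck,
\emph{Sharper character value estimates for groups of Lie type},
J. Algebra \textbf{174} (1995), 229--266.

\bibitem{GowersSz}
W.~T. Gowers,
\emph{A new proof of Szemer\'edi's theorem},
Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{GowersQR}
W.~T. Gowers,
\emph{Quasirandom groups},
Combin. Probab. Comput. \textbf{17} (2008), 363--387.

\bibitem{GT}
B.~Green and T.~Tao,
\emph{The primes contain arbitrarily long arithmetic progressions},
Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{GTlinear}
B.~Green and T.~Tao,
\emph{Linear equations in primes},
Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{HLY}
R.~Han, M.~T. Lacey and F.~Yang,
\emph{A polynomial Roth theorem for corners in finite fields},
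Mathematika \textbf{67} (2021), 885--896.

\bibitem{HeShao}
D.~He and X.~Shao,
\emph{On the multidimensional polynomial Szemer\'edi theorem},
arXiv:2611.17136.

\bibitem{Kuca}
B.~Kuca,
\emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control},
Adv. Math. \textbf{448} (2024), Paper No.~109700.

\bibitem{Lewko}
M.~Lewko,
\emph{An improved non-linear Roth-type theorem in finite fields},
arXiv:2604.27501.

\bibitem{LSTW}
J.~Li, C.-Y.~Shen, T.~T. Truong and L.~Wu,
\emph{Polynomial corners in finite fields beyond the distinct-degree case},
arXiv:2609.13891.

\bibitem{Peluse3}
S.~Peluse,
\emph{Three-term polynomial progressions in subsets of finite fields},
Israel J. Math. \textbf{228} (2018), 379--405.

\bibitem{PeluseMix}
S.~Peluse,
\emph{Mixing for three-term progressions in finite simple groups},
Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 279--286.

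\bibitem{PeluseDuke}
S.~Peluse,
\emph{On the polynomial Szemer\'edi theorem in finite fields},
Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{PP}
S.~Peluse and S.~Prendiville,
\emph{Quantitative bounds in the nonlinear Roth theorem},
Invent. Math. \textbf{238} (2024), 865--903.

\bibitem{Tao}
T.~Tao,
\emph{Mixing for progressions in nonabelian groups},
Forum Math. Sigma \textbf{1} (2013), e2.

\bibitem{TZ}
T.~Tao and T.~Ziegler,
\emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors},
Discrete Anal. (2016), Paper No.~13.

\bibitem{Terras}
A.~Terras,
\emph{Fourier analysis on finite groups and applications},
Cambridge University Press, 1999.

\end{thebibliography}
\end{document}
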